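\documentclass{amsart}
\usepackage{amsfonts,amssymb,amscd}

\title[The Hassett--Keel Program for Stable Maps]{The Hassett--Keel Program for Moduli Spaces of Stable Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pro}{\mathbf{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cur}{\mathfrak{C}}
\newcommand{\W}{\mathfrak{W}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Maps}{\mathfrak{Maps}}
\newcommand{\vir}{\mathrm{vir}}
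\newcommand{\ps}{\mathrm{ps}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\begin{abstract}
We show that every symmetric compactification of $\M_{g,n+d}$ by Gorenstein curves, subject to a bound on the number of branches at a point, induces a compactification of the space of degree $d$ maps to a projective scheme $X$. In particular the Hassett--Keel program extends through the second flip to the Kontsevich spaces $\Mbar_{g,n}(X,\beta)$, in every genus and for every target. The resulting moduli spaces are projective, and each wall-crossing is a variation of GIT. We compute the change in all descendant Gromov--Witten invariants at the first wall. We also show that for $g\geq 24$ no continuation of the program by local complete intersection curves can remove all contracted components.
\end{abstract}

\maketitle

\section{Introduction}
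This paper constructs alternative compactifications of the spaces of maps from curves of any genus to a projective scheme $X$, in which the domain may have singularities worse than nodes. We obtain them from compactifications of the moduli spaces of pointed curves, by a procedure which does not depend on the list of singularities allowed. Everything is over $\C$.

Baldwin and Swinarski \cite{BS} presented $\Mbar_{g,n}$ and $\Mbar_{g,n}(\Pro^r,d)$ as geometric invariant theory (GIT) quotients. They suggested that varying such quotients could be used to study the minimal model programs of both spaces. For curves this has since been done. The first three steps of the Hassett--Keel program introduce cusps, tacnodes and ramphoid cusps, at the critical values $\alpha=9/11$, $7/10$ and $2/3$; see \cite{Sch,HH1,HH2,AFSW,AFS1,AFS2}. For maps, the work we know of which changes the singularities of the domain is in low genus. Viscardi \cite{Vi} extended Smyth's genus one spaces \cite{Sm1,Sm2} to maps. Battistella, Carocci and Manolache \cite{BCM} related cuspidal maps of genus one to the reduced invariants of the quintic. Gorenstein curves also underlie the desingularisations of \cite{RSW,BC} in genus one and two. Other birational models of Kontsevich spaces come from weighting the marked points \cite{AG,BM}, or are special to genus zero \cite{CCC}.

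One cannot simply repeat the arguments used for curves. Those start from a smooth irreducible stack, and a Kontsevich space of positive genus is in general neither. Nor is it clear that a map survives when its domain is modified. Indeed, a map which is constant on an elliptic tail need not factor through the cusp which replaces the tail.

Our method is as follows. Embed $X$ so that every curve in it has degree at least some integer $c$. As in Fulton and Pandharipande's construction \cite{FP}, a general hyperplane section turns a map of degree $d$ into a curve with $d$ extra marked points. Given a compactification $\V$ of $\M_{g,n+d}$, we call the map $\V$-stable if this pointed curve lies in $\V$. The key fact is that a component carrying $c$ of the extra points cannot be contracted to a singularity with fewer than $c$ branches. It follows that the map extends to the limit of the pointed curve in $\V$, whatever that limit is. This one argument shows that $\V$-stability is independent of the hyperplane, that $\V$-stable limits exist, and that maps and pointed curves have the same Hilbert--Mumford criterion.

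The main theorems are stated in Section \ref{finished}. Theorem \ref{general} says that $\V$-stable maps have a proper good moduli space. It is projective if the moduli space of $\V$ is polarised by a combination of the classes $\kappa$, $\lambda$ and $\psi_i$. Theorem \ref{HK} applies this to the Hassett--Keel program. One consequence is that the dimension of the target selects a wall. After twisting by a suitable discriminant, the virtual log canonical class is ample on the model at $9/11$ for maps to $\Pro^2$, and on the model at $7/10$ for maps to $\Pro^3$.

Between the first two walls the moduli stack is Deligne--Mumford, and for smooth $X$ it defines `pseudostable' Gromov--Witten invariants. Theorem \ref{GW} computes them in all genera. If $N=\dim X$, their generating function is the usual descendant potential after the translation
\[
t(z)\longmapsto t(z)+\frac{\hbar}{24}\sum_{j\geq 0}c_{N-2-j}(X)\,z^j .
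\]
This has the same shape as the wall-crossing formula for quasimaps \cite{Zh}. For the quintic in genus one it agrees with \cite{BCM}.

We should be clear about what is not done here. We construct no new compactification of $\M_{g,n}$, so the program for maps is carried only as far as the published program for pointed curves. Theorem \ref{general} will apply to any later step satisfying Definition \ref{cptn}. We give no formula for invariants at the second and third walls, where the stacks have positive-dimensional stabilisers. Finally, one might hope that the program ends in a space of finite maps. Theorem \ref{nogo} shows that for $g\geq 24$ this is impossible with local complete intersection domains.

The paper is laid out as follows. Section \ref{review} collects the results we quote. In Section \ref{defs} we define $\V$-stable maps and cover their stack by charts which are affine over $[\V/S_d]$. Section \ref{limits} contains the extension argument, and Section \ref{lin} constructs the ample line bundles. In Section \ref{tails} we compare virtual classes across the first wall. The proofs are completed in Section \ref{finished}.

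\section{Background Material}\label{review}

\subsection{Good moduli spaces}
Our stacks are quotients $[J/G]$, with $J$ quasi-projective and $G$ reductive. A good moduli space is then the same thing as a good quotient of $J$.

\begin{proposition}[\cite{Al}]\label{gms}
Let $\mathcal{X}$ have a good moduli space $\mathbf{X}$.
\begin{enumerate}
\item[(i)] If $\mathcal{Y}\to\mathcal{X}$ is affine of finite type, then $\mathcal{Y}$ has a good moduli space which is affine over $\mathbf{X}$. It is finite over $\mathbf{X}$ if $\mathcal{Y}\to\mathcal{X}$ is finite.
\item[(ii)] A line bundle on $\mathcal{X}$ descends to $\mathbf{X}$ if the stabilisers of closed points act trivially on its fibres. Its sections then descend as well.\hfill$\Box$
\end{enumerate}
\end{proposition}

Write $\Theta=[\mathbb{A}^1/\Gm]$. For a discrete valuation ring $R$ with uniformiser $\varpi$, set
\[
\Theta_R=[\Spec R[x]/\Gm],\qquad \overline{ST}_R=[\Spec (R[x,y]/(xy-\varpi))/\Gm],
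\]
where $x$ and $y$ have weights $1$ and $-1$. Each is a regular stack with a unique closed point $0$. This point has codimension two, and its complement has finitely many points.

\begin{theorem}[\cite{AHH} Theorem A]\label{ahh}
Let $\mathcal{X}$ be an algebraic stack of finite type over $\C$ with affine diagonal. It has a separated good moduli space if and only if all morphisms from $\Theta_R\setminus 0$ and $\overline{ST}_R\setminus 0$ to $\mathcal{X}$ extend uniquely over $0$. This space is proper if and only if $\mathcal{X}$ satisfies the existence part of the valuative criterion, allowing extensions of $R$.\hfill$\Box$
\end{theorem}

Let $L$ be a line bundle on $\mathcal{X}$. A point $x$ is \emph{$L$-semistable over $\mathbf{X}$} if, locally on $\mathbf{X}$, some section of a positive power of $L$ is non-zero at $x$. By the relative Hilbert--Mumford criterion \cite{GHH}, this depends only on the weights of $L$ at the origin for morphisms $\Theta\to\mathcal{X}$ sending $1$ to $x$.

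\subsection{Compactifications of the moduli space of curves}\label{curves}
Consider the stack of connected reduced Gorenstein projective curves of arithmetic genus $g$ with $m$ distinct smooth marked points. Let $\Cur_{g,m}$ be the closure in it of the locus of smooth curves. The local complete intersection (lci) curves form a smooth open substack. We write $\Sigma$ for the sum of the markings, and set
\[
\lambda=\det R\pi_*\omega,\qquad \kappa=\langle\omega(\Sigma),\omega(\Sigma)\rangle .
\]
Here $\langle\ ,\ \rangle$ is the Deligne pairing \cite{De}. A section of $A$ whose zero scheme $D$ is finite and flat over the base gives an isomorphism $\langle A,M\rangle\cong\Nm_D(M|_D)$. We often write line bundles additively.

\begin{definition}\label{cptn}
A \emph{compactification of type $(g,n,d)$} is an open substack $\V\subset\Cur_{g,n+d}$ of finite type such that:
\begin{enumerate}
\item[(i)] $\omega(\Sigma)$ is ample on every curve in $\V$;
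\item[(ii)] $\V$ is invariant under the group $S_d$ permuting the last $d$ markings;
\item[(iii)] $\V$ has a proper good moduli space.
\end{enumerate}
We write $b(\V)$ for the largest number of branches at a point of a curve in $\V$. We say that $\V$ is \emph{tautologically polarised} if, for some rational numbers $u,v,w_i,w$, the class
\begin{equation}\label{taut}
u\kappa+v\lambda+\sum_{i\leq n}w_i\psi_i+w\sum_{i>n}\psi_i
\end{equation}
descends to an ample $\Q$-line bundle on the good moduli space.
\end{definition}

Smyth's spaces in genus one \cite{Sm1,Sm2} are examples. Our main examples are the stacks $\Mbar_{g,m}(\alpha)$ of \emph{$\alpha$-stable curves} \cite{AFSW}. These consist of the curves with $\omega(\Sigma)$ ample which satisfy the following conditions.
\begin{center}
\begin{tabular}{lll}
$\alpha$ & singularities & forbidden subcurves\\ \hline
$(9/11,1]$ & $A_1$ & none\\
$9/11$ & $A_1,A_2$ & none\\
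$(7/10,9/11)$ & $A_1,A_2$ & elliptic tails\\
$7/10$ & $A_1,A_2,A_3$ & elliptic tails\\
$(2/3,7/10)$ & $A_1,A_2,A_3$ & elliptic tails and chains\\
$2/3$ & $A_1,\ldots,A_4$ & elliptic tails and chains\\
$(2/3-\epsilon,2/3)$ & $A_1,\ldots,A_4$ & these and Weierstrass chains
\end{tabular}
\end{center}
In each case the subcurves are forbidden when attached in the ways listed in \cite{AFSW}. We use only that a forbidden subcurve is connected and contains at most two marked points, and that being forbidden does not depend on the markings off the subcurve.

\begin{theorem}[\cite{AFSW,AFS1,AFS2}]\label{afs}
Let $m\geq 3$, and let $\alpha\in(2/3-\epsilon,1]$ be rational.
\begin{enumerate}
\item[(i)] $\Mbar_{g,m}(\alpha)$ is open in $\Cur_{g,m}$ and of finite type. It has a projective good moduli space, on which the following class is ample:
\[
K+\alpha\delta+(1-\alpha)\psi=(2-\alpha)\kappa+(12\alpha-11)\lambda .
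\]
\item[(ii)] For $\alpha_c\in\{9/11,7/10,2/3\}$, the open substack $\Mbar_{g,m}(\alpha_c\pm\epsilon)$ of $\Mbar_{g,m}(\alpha_c)$ is the locus which is $\pm(\delta-\psi)$-semistable over the good moduli space.\hfill$\Box$
\end{enumerate}
\end{theorem}
The equality in (i) follows from $K=13\lambda-2\delta+\psi$ and $\kappa=12\lambda-\delta+\psi$. Since $13\lambda-(2-\alpha_c)(\delta-\psi)$ descends, we may replace $\delta-\psi$ by $\lambda$ in (ii).

At the first wall there is also a proper birational morphism of stacks
\begin{equation}\label{contraction}
\Mbar_{g,m}\longrightarrow\Mbar_{g,m}(9/11-\epsilon).
\end{equation}
It comes from a morphism of universal curves which contracts each elliptic tail to a cusp and is an isomorphism elsewhere; see \cite{HH1}, and \cite{CTV} for marked points. The contraction is local near each tail. It may therefore be applied to any family of nodal curves with a chosen locus of disjoint elliptic tails, open and closed in the scheme of nodes. To do so, add markings \'etale locally so that the family is stable and no other tail is unmarked, and then use (\ref{contraction}).

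\subsection{Virtual classes}\label{virtual}
Let $X$ be smooth, and let $\pi:C\to\B$ be a family of Gorenstein curves. The space of maps from the fibres to $X$ has the perfect relative obstruction theory $(R\pi_*f^*T_X)^\vee$ \cite{BF}. This defines a virtual pull-back from cycles on $\B$. The virtual class is the pull-back of $[\B]$. Virtual pull-backs respect rational equivalence, commute with projective push-forward, and compose for compatible obstruction theories \cite{Ma}. The virtual class is also preserved by push-forward along a proper birational change of base of Deligne--Mumford type \cite{Co,HW}.

\section{Constructing $\M(\V)$: Core Definitions and Strategy}\label{defs}

\subsection{The stack $\M(\V)$ and its charts}
{\bf Notation.} Fix a projective scheme $X\subset\Pro^r$, a curve class $\beta$ of degree $d>0$, and a compactification $\V$ of type $(g,n,d)$. We assume throughout that
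\begin{equation}\label{c}
\mbox{every curve in $X$ has degree at least }c:=\max\{3,\ b(\V)+1\}.
\end{equation}
For a map $f:(C,x_1,\ldots,x_n)\to X$ we abbreviate the markings to $x$. Following \cite{FP,BS}, we set
\[
A=f^*\Os(1),\qquad \LL=\omega_C(x_1+\cdots+x_n)\otimes A .
\]
Let $\Maps$ be the stack of maps of class $\beta$ from curves in $\Cur_{g,n}$ for which $\LL$ is ample.

{\it Remark.} Condition (\ref{c}) is arranged by a Veronese embedding. For $\alpha$-stable curves $c=3$. A planar singularity with $b$ branches forces $g\geq\binom{b-1}{2}$, so a Veronese embedding of degree $g+3$ serves for every compactification by curves with planar singularities.

\begin{definition}
A linear form $h$ is \emph{transverse} to $f$ if the zero scheme $D_h$ of $f^*h$ consists of $d$ distinct smooth unmarked points. A pair $(h,h')$ is \emph{transverse} if $h$ is transverse and $f^*h'$ has no zero on $D_h$.

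The map $f$ is \emph{$\V$-stable} if $(C,x,D_h)$ lies in $\V$ for some transverse $h$. We write $\M(\V)\subset\Maps$ for the open substack of $\V$-stable maps.
\end{definition}

Since the characteristic is zero, a general pair is transverse. Any finite set of maps, over any extension fields of $\C$, therefore has a common transverse pair with coefficients in $\C$. For independent forms $h,h'$, let $U_{h,h'}\subset\M(\V)$ be the open substack where $(h,h')$ is transverse and $(C,x,D_h)\in\V$. We call it a \emph{chart}.

\begin{proposition}[cf.\ \cite{FP} Section 3]\label{affine}
The morphism $U_{h,h'}\to[\V/S_d]$ sending $f$ to $(C,x,D_h)$ is affine and of finite type.
\end{proposition}
\begin{proof}
Choose coordinates with $z_0=h$ and $z_1=h'$. Let $(C,x,D)$ be a family in $[\V/S_d]$ over a scheme $S$. A lift to $U_{h,h'}$ is a tuple of sections $s_1,\ldots,s_r$ of $\Os(D)$, subject to three conditions:
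\begin{enumerate}
\item[(i)] $s_1|_D$ vanishes nowhere;
\item[(ii)] $(1_D,s_1,\ldots,s_r)$ satisfies the equations of $X$;
\item[(iii)] the resulting map has class $\beta$.
\end{enumerate}
The functor of sections of a line bundle on a flat projective family is represented by an affine $S$-scheme of finite type. Condition (i) inverts a norm, (ii) is closed, and (iii) is open and closed.
\end{proof}

The same argument works with $(h,h')$ as parameters. The union of the charts over the parameter space is thus of finite type, and it surjects onto $\M(\V)$. So $\M(\V)$ is of finite type. Choose $a$ such that $\LL^a$ is always very ample and non-special, and let $W$ be a vector space of dimension $h^0(\LL^a)$. As in \cite{BS}, we obtain a presentation
\begin{equation}\label{J}
\M(\V)=[J(\V)/PGL(W)],
\end{equation}
where $J(\V)$ is locally closed in the Hilbert scheme of pointed curves in $\Pro(W)\times\Pro^r$. In particular $\M(\V)$ has affine diagonal.

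\subsection{Strategy}
By Propositions \ref{gms} and \ref{affine}, every chart has a separated good moduli space. We shall show that any finite set of points lies in a single chart. Theorem \ref{ahh} then gives a separated good moduli space for $\M(\V)$. For properness we must extend maps to limits taken in $\V$. For projectivity we shall find a line bundle whose sections cut out the complements of the charts.

\section{Limits of Pointed Curves are Limits of Maps}\label{limits}

Let $R$ be a complete discrete valuation ring over $\C$, with fraction field $K$ and algebraically closed residue field. Let $f:(C,x)\to X$ be a $K$-point of $\Maps$. After extending $K$, we may assume that the components of $C$, and the finitely many points we consider, are defined over $K$. Let $\tilde C_i$ be the normalisations of the components on which $f$ is not constant. Let $B_i\subset\tilde C_i$ be the preimage of the singular and marked points of $C$.

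\begin{definition}
A \emph{model} of $f$ is a collection of families of nodal curves $\mathcal{Y}_i\to\Spec R$, with generic fibres $\tilde C_i$, to which $f$ extends. A pair $(h,h')$ of linear forms over $R$ is \emph{transverse to the model} if, on each special fibre, $h$ has only simple zeros at smooth points, and none of these is a zero of $h'$ or lies in the closure of $B_i$.
\end{definition}

Models exist after a finite extension of $K$, by the properness of the spaces of stable maps. A general pair over $\C$ is transverse to a given model. A pair transverse to a model is also transverse to $f$. Indeed $C$ is connected, so every contracted component has the same image as a point of some $B_i$.

\begin{proposition}\label{extend}
Let $(h,h')$ be transverse to a model of $f$. Let $(\mathcal{C},x,\mathcal{D})$ be any family in $\V$ over $R$ with generic fibre $(C,x,D_h)$. Then $f$ extends to $\mathcal{C}$. The pair $(h,h')$ is transverse on the special fibre $C_0$, and $h$ cuts out $\mathcal{D}$.
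\end{proposition}
\begin{proof}
We first show that $\mathcal{C}$ agrees with the model near $\mathcal{D}$. Let $\nu:\mathcal{C}_i\to\mathcal{C}$ be the normalisation of the component of $\mathcal{C}$ corresponding to $\tilde C_i$. As $C_0$ is reduced, $\mathcal{C}$ is smooth over $R$ at the generic points of $C_0$. So the vertical curves of $\mathcal{C}_i$ map birationally to distinct components of $C_0$. At most $b(\V)$ of them pass through any point $z$, and only one does if $\nu(z)$ is a smooth point of $C_0$.

Choose a regular surface $Z$ with proper birational morphisms to $\mathcal{Y}_i$ and $\mathcal{C}_i$. A point $y\in D_h\cap\tilde C_i$ specialises to a smooth point $\bar y$ of the special fibre of $\mathcal{Y}_i$. Let $E_y\subset Z$ be the fibre over $\bar y$. The $E_y$ are connected and disjoint. Fix a component $\Gamma$ of the special fibre of $\mathcal{Y}_i$ containing some $\bar y$, and let $\Gamma'\subset Z$ be its strict transform.

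{\it Step 1. The curve $\Gamma'$ is not contracted in $\mathcal{C}_i$.} The map is not constant on $\Gamma$, so by (\ref{c}) at least $c$ of the points $\bar y$ lie on $\Gamma$. Suppose that $\Gamma'$ maps to a point $z$. For each of these $y$, the image of $E_y$ is connected and contains $z$. Either it equals $z$, and the section $y$ passes through $z$, or it contains a vertical curve through $z$. Different $y$ give different curves.

If none of these sections passes through $z$, we have $c>b(\V)$ curves through $z$, which is impossible. If one does, then $\nu(z)$ is a smooth point of $C_0$, and no other section passes through it. The remaining points then give $c-1\geq 2$ curves through $z$, which is again impossible.

{\it Step 2. The image $T$ of $E_y$ in $\mathcal{C}_i$ is a point.} The only vertical curve of $Z$ which meets $E_y$ without lying in it is $\Gamma'$. The fibres of $Z\to\mathcal{C}_i$ are connected, so Step 1 shows that the preimage of $T$ is $E_y$. Hence there are neighbourhoods $O'$ of $T$ and $O$ of $\bar y$, and a proper birational morphism $\mu:O'\to O$ which is an isomorphism off $T$. Take $O$ to be smooth over $R$, and disjoint from the closures of $B_i$ and of $D_h\setminus\{y\}$.

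Then $\nu|_{O'}$ is a local isomorphism in codimension one. Writing $y$ also for the closure of $y$ in either surface, we find
\[
\nu^*\omega_{\mathcal{C}}(\Sigma)|_{O'}=K_{O'}+y=\mu^*(K_O+y)+F .
\]
The divisor $F$ is supported on $T$. It is effective, because a regular curve on a regular surface is a canonical pair. If $T$ were a curve, ampleness of $\omega(\Sigma)$ would give $F$ positive degree on each component of $T$. Then $F\neq0$ and $F^2>0$, contradicting the negative definiteness of an exceptional curve. So $T$ is a point and $\mu$ is an isomorphism.

The point $\nu(T)$ is marked, so $\mathcal{C}$ is smooth there. Thus $\mathcal{C}$ and $\mathcal{Y}_i$ are isomorphic near the section $y$.

{\it Step 3. The map extends.} Choose coordinates over $R$ with $z_0=h$ and $z_1=h'$. The functions $s_j=f^*(z_j/z_0)$ are sections of $\Os(\mathcal{D})$ on the generic fibre. By Step 2 they are regular, as sections of $\Os(\mathcal{D})$, near $\mathcal{D}$.

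Let $k\geq0$ be least such that $\varpi^ks_j$ is a section on all of $\mathcal{C}$, and suppose $k>0$. Its restriction to $C_0$ is non-zero, by minimality. It vanishes near $\mathcal{D}\cap C_0$, so it is a regular function on $C_0$ which has a zero. This is impossible on a connected reduced projective curve. Hence $k=0$.

By Step 2 again, $s_1$ has no zero on $\mathcal{D}$. So $(1_{\mathcal{D}},s_1,\ldots,s_r)$ defines a morphism $\mathcal{C}\to\Pro^r$ with the stated properties. It factors through $X$ because $\mathcal{C}$ is flat over $R$.
\end{proof}

\begin{corollary}\label{independent}
If $f$ is $\V$-stable, then $(C,x,D_h)\in\V$ for every transverse $h$. Hence any finite set of points of $\M(\V)$ lies in one chart.
\end{corollary}
\begin{proof}
Let $f$ be defined over an algebraically closed field $k$. Let $h_0$ and $h_1$ be transverse, with $(C,x,D_{h_1})\in\V$. Put $h=h_0+th_1$ over $R=k[[t]]$. Since $\V$ is open, $(C_K,x,D_h)\in\V$. By Theorem \ref{ahh}, this curve extends to a family $\mathcal{C}$ in $\V$ after an extension of $R$.

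For general $h'$, the pair $(h,h')$ is transverse to the constant model $\tilde C_i\times\Spec R$. By Proposition \ref{extend}, the map $f_K$ extends to $\mathcal{C}$, and on the special fibre $h_0$ is transverse and $(C_0,x,D_{h_0})\in\V$. Now $h_0$ is transverse on both fibres. So $(\mathcal{C},x,D_{h_0})$ is a second family of pointed curves, and its special fibre lies in $\V$. Its generic fibre $(C,x,D_{h_0})_K$ therefore lies in $\V$ too.
\end{proof}

\begin{corollary}\label{existence}
The stack $\M(\V)$ satisfies the existence part of the valuative criterion.
\end{corollary}
\begin{proof}
Given a $\V$-stable map over $K$, choose a model and a pair transverse to it. By Corollary \ref{independent} we have $(C,x,D_h)\in\V$. Take a limit in $\V$ and apply Proposition \ref{extend}.
\end{proof}

\begin{corollary}\label{theta}
Let $f\in U_{h,h'}(\C)$. Every morphism $\Theta\to[\V/S_d]$ sending $1$ to $(C,x,D_h)$ lifts to a morphism $\Theta\to U_{h,h'}$ sending $1$ to $f$.
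\end{corollary}
\begin{proof}
The morphism is a $\Gm$-equivariant family over $\mathbb{A}^1$, trivialised over $\Gm$. The map $f$ defines invariant sections $s_j$ over $\Gm$. Proposition \ref{extend}, applied to the constant model over $\C[[t]]$, shows that they extend over $0$ and define a map in $U_{h,h'}$.
\end{proof}

\section{The Linearisations to be Used}\label{lin}

\subsection{The discriminant}
On $\Maps$ we have the line bundles $\lambda$ and $\psi_i$, and we define
\[
\kappa=\langle\LL,\LL\rangle,\qquad \T=\langle A,\LL\rangle\otimes\langle A,A\rangle .
\]
On a chart $\LL\cong\omega(\Sigma)$, so $\kappa$, $\lambda$ and $\psi_i$ are pulled back from the bundles of the same names on $[\V/S_d]$.

Wherever $(h,h')$ is transverse, the derivative of $f^*h$ trivialises $\LL|_{D_h}$, and $f^*h'$ trivialises $A|_{D_h}$. Taking norms trivialises both factors of $\T$. Denote the resulting section of $\T$ by $\tau_{h,h'}$. The class $\sum_{i>n}\psi_i$ pulls back to $\Nm_{D_h}(\omega)\cong\Nm_{D_h}(A)^{-1}$, so it too is trivial on each chart.

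The next lemma is a version of the branch divisor of Fantechi and Pandharipande.

\begin{lemma}[cf.\ \cite{FaP}]\label{disc}
Let $S$ be a normal algebraic stack of finite type with a morphism to $\M(\V)$. Then $\tau_{h,h'}$ extends to a section of $\T$ on $S$, whose non-vanishing locus is the preimage of $U_{h,h'}$.
\end{lemma}
\begin{proof}
First take a single map over an algebraically closed field. We claim that $\tau_{h,h'}$ is a polynomial in $(h,h')$, vanishing exactly at the pairs which are not transverse. The Deligne pairing is the tensor product of the pairings on the components of the normalisation, so we may treat these separately.

A component $\Gamma$ contracted to a point $z$ contributes a non-zero constant times $h(z)^{\deg\LL|_\Gamma}$, and this exponent is positive.

On a component $\tilde C_i$ which is not contracted, $\LL$ pulls back to $\omega_{\tilde C_i}(B'_i)\otimes A$. Here $B_i'$ is the sum of the conductor and the markings, and has support $B_i$. If $h$ does not vanish identically on $\tilde C_i$, both norms are defined and depend regularly on $(h,h')$. Their product vanishes precisely when $h$ has a multiple zero, a zero in $B_i$, or a zero in common with $h'$. The remaining $h$ form a linear subspace of codimension at least two, so the product is a polynomial. It is homogeneous of positive degree in $h|_{\tilde C_i}$, and hence vanishes on that subspace. This proves the claim.

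For the lemma we may assume that $S$ is a normal variety, by smooth descent. Let $(h,h')$ vary in $\mathbb{A}^{2r+2}$. The section $\tau$ is defined on an open subset of $S\times\mathbb{A}^{2r+2}$ which meets every fibre over $S$. Each divisor in the complement therefore dominates $S$. By the claim for the geometric generic point of $S$, the section has no pole along such a divisor. So it is regular. On each fibre it agrees with the polynomial of the claim on a dense open set, and hence everywhere. Now restrict to the given pair and use Corollary \ref{independent}.
\end{proof}

\subsection{Ampleness and the numerical criterion}
\begin{proposition}\label{ample}
Suppose that $\M(\V)$ has a proper good moduli space $\mathbf{M}$. Let $\Lambda$ be a $\Q$-line bundle on $\M(\V)$ whose restriction to each chart is pulled back from an ample $\Q$-line bundle on the good moduli space of $[\V/S_d]$. Then $\Lambda+M\T$ descends to an ample $\Q$-line bundle on $\mathbf{M}$ for all sufficiently large $M$.
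\end{proposition}
\begin{proof}
Cover $\M(\V)$ by finitely many charts $U_j$. Choose $m>0$ so that $\Lambda^m$ is a line bundle which on each $U_j$ is pulled back from a very ample one. All stabilisers act trivially on $\Lambda^m$ and on $\T$, as one sees on the charts. So both bundles descend to $\mathbf{M}$.

Let $\M^\nu$ be the normalisation of the reduced stack underlying $\M(\V)$. Its good moduli space $\mathbf{M}^\nu$ is finite and surjective over $\mathbf{M}$. By Lemma \ref{disc}, the preimage $U_j^\nu$ of $U_j$ is the non-vanishing locus of a section $\tau_j$ of $\T$. By Proposition \ref{affine}, it is covered by the non-vanishing loci $U^\nu_{jk}$ of finitely many sections $\sigma_{jk}\in H^0(U_j^\nu,\Lambda^m)$, where each $U^\nu_{jk}$ has an affine good moduli space.

For all large $M$, the section $\sigma_{jk}\tau_j^{mM}$ extends to $\M^\nu$ with non-vanishing locus exactly $U^\nu_{jk}$. Thus $\mathbf{M}^\nu$ is covered by affine non-vanishing loci of sections of $\Lambda^m\otimes\T^{mM}$, and this bundle is ample. Ampleness on a proper algebraic space may be checked on a finite surjective cover.
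\end{proof}

\begin{proposition}\label{vgit}
Suppose that $\M(\V)$ has a good moduli space. A point $f\in U_{h,h'}(\C)$ is $\pm\lambda$-semistable over it if and only if $(C,x,D_h)$ is $\pm\lambda$-semistable over the good moduli space of $\V$.
\end{proposition}
\begin{proof}
Let $\Theta\to\M(\V)$ send $1$ to $f$. The bundle $\T$ has weight zero at the origin, since the origin maps into some chart. So the section $\tau_{h,h'}$ of Lemma \ref{disc} is a non-zero constant on $\Theta$. Hence $\Theta$ maps into $U_{h,h'}$, and from there to $[\V/S_d]$. Conversely, every morphism $\Theta\to[\V/S_d]$ sending $1$ to $(C,x,D_h)$ arises in this way, by Corollary \ref{theta}. Such a morphism also lifts to the finite \'etale cover $\V$. The weights of $\lambda$ agree, so the two numerical criteria are the same.
\end{proof}

\section{Virtual Classes on the Two Sides of the First Wall}\label{tails}

In this section $X$ is smooth of dimension $N$, and $c=3$. Write $\M^+$, $\M^0$ and $\M^-$ for the stacks $\M(\V)$ with $\V=\Mbar_{g,n+d}(\alpha)$, where $\alpha$ is $1$, $9/11$ and $9/11-\epsilon$ respectively. Thus $\M^+=\Mbar_{g,n}(X,\beta)$. The stack $\M^0$ allows cusps, and $\M^-$ allows cusps but no contracted elliptic tails. We call the maps in $\M^-$ \emph{pseudostable}, and add subscripts $g,n$ when they are needed.

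\subsection{Weighted curves}
We use a variant of the stack of weighted curves of \cite{Co,BCM}. Let $\W$ be the stack of $n$-pointed curves with nodes and cusps, together with an integer weight on each component. The weights sum to $d$ and add under generisation, and each is either zero or at least three. We require $\omega(\sum x_i)$ to have positive degree on the components of weight zero. This stack is \'etale over the smooth stack of unweighted curves.

A \emph{ghost tail} is an elliptic tail of weight zero. Distinct ghost tails are disjoint, since $d>0$. Let $\W^+\subset\W$ be the locus without cusps, and $\W^-$ the locus without ghost tails. Then $\M^0$ is the stack of maps over $\W$ with class $\beta$ and multidegree given by the weights, and $\M^\pm$ is the preimage of $\W^\pm$.

Contracting all ghost tails defines a morphism $\W^+\to\W^-$. Marking as many points on each component as its weight gives a smooth cover of $\W^-$. Over this cover the morphism is the restriction of (\ref{contraction}) to an open subset of its target. It is therefore proper, birational and of Deligne--Mumford type. Set
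\[
\mathcal{N}=\M^-\times_{\W^-}\W^+ .
\]
By Section \ref{virtual}, the class $[\mathcal{N}]^{\vir}$ pushes forward to $[\M^-]^{\vir}$.

\begin{lemma}[cf.\ \cite{BCM}]\label{closed}
Let $\sigma:\tilde C\to C'$ be a contraction of elliptic tails of weight zero in a family of weighted curves. Composition with $\sigma$ is a proper morphism from the space of maps $C'\to X$ to the space of maps $\tilde C\to X$, both with the given multidegrees.
\end{lemma}
\begin{proof}
Work over a discrete valuation ring. The sheaf $\sigma_*\Os_{\tilde C}/\Os_{C'}$ has no $\varpi$-torsion. Indeed, a function on $C'$ which vanishes on the special fibre of $\tilde C$ also vanishes on the special fibre of $C'$, since that fibre is reduced. A map from $\tilde C$ which contracts the tails factors through $\Spec\sigma_*\Os_{\tilde C}$. If it factors through $C'$ on the generic fibre, it therefore does so everywhere, and uniquely.
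\end{proof}

In particular there is a proper morphism $\mathcal{N}\to\M^+$. Attaching contracted elliptic tails at the last $k$ markings then gives proper morphisms
\[
\xi_k:\mathcal{N}_{g-k,n+k}\times(\Mbar_{1,1})^k\longrightarrow\Mbar_{g,n}(X,\beta).
\]
Let $\lambda_i$ be the Hodge class of the $i$th tail, and put
\[
P_i(z)=\sum_{j=0}^N\ev_{n+i}^*c_{N-j}(X)\,z^j,\qquad
\gamma_i=\frac{P_i(\psi_{n+i})-P_i(-\lambda_i)}{\psi_{n+i}+\lambda_i}.
\]
The division takes place in the polynomial ring.

\subsection{The comparison}
\begin{proposition}\label{cycle}
In the rational Chow group of $\Mbar_{g,n}(X,\beta)$,
\[
[\Mbar_{g,n}(X,\beta)]^{\vir}=\sum_{k=0}^g\frac{1}{k!}\,\xi_{k*}\Big(\gamma_1\cdots\gamma_k\cap\big([\mathcal{N}_{g-k,n+k}]^{\vir}\times[\Mbar_{1,1}]^k\big)\Big).
\]
\end{proposition}
\begin{proof}
We deform to the normal cones of all the ghost tail divisors at once.

{\it Step 1. The base.} Locally on $\W^+$, let $t_1,\ldots,t_l$ be the smoothing parameters of the nodes which attach ghost tails. Let $s$ be the coordinate at $0\in\Pro^1$. The ideal $\prod_i(t_i,s)$ does not depend on the choices made. Let $\B$ be the blow-up of $\W^+\times\Pro^1$ in this ideal.

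Locally $\B$ is the fibre product of the blow-ups in the ideals $(t_i,s)$. On it we may write $t_i=e_iu_i$, where $e_i=0$ is the $i$th exceptional divisor and $u_i=0$ is the strict transform of $t_i=0$. The fibre $\B_1$ over $s=1$ is $\W^+$. The fibre $\B_0$ is locally the product of a smooth stack with $l$ copies of the nodal curve $\mathbb{A}^1\cup\Pro^1$. In particular it is reduced.

Let $\mathfrak{P}_k$ be the fibre product of the bundles $\Pro(N_i\oplus\Os)$ over $\W^+_{g-k,n+k}\times(\Mbar_{1,1})^k$. Here $N_i$ is the line of smoothings of the $i$th node, so
\[
c_1(N_i)=-\psi_{n+i}-\lambda_i .
\]
The natural morphism $j_k:\mathfrak{P}_k\to\B_0$ is finite of degree $k!$ onto the union of the components with $k$ exceptional factors. Therefore
\begin{equation}\label{equiv}
[\B_1]\sim[\B_0]=\sum_k\frac{1}{k!}\,j_{k*}[\mathfrak{P}_k].
\end{equation}

{\it Step 2. The curves.} Let $C\to\B$ be the pull-back of the universal curve. At the $i$th node it has equation $xy=e_iu_i$, with $y$ the coordinate on the tail. Blow up the ideal $(y,e_i)$ at each such node, obtaining $\tilde C\to C$. The two charts are
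\[
xv=u_i,\quad y=e_iv\qquad\mbox{and}\qquad yv'=e_i,\quad x=u_iv' .
\]
So $\tilde C$ is a family of nodal curves. It has a rational bridge over $e_i=u_i=0$, to which we give weight zero. Let $\tilde C\to C'$ contract the elliptic tails attached at the nodes $y=v'=0$.

Thus $C'$ has the original tail where $u_i=0$ and $e_i\neq0$. It has a cusp where $e_i=0$ and $u_i\neq0$, and a cuspidal ghost tail where $e_i=u_i=0$. It defines a morphism $\B\to\W$. Put $\mathcal{Z}=\M^0\times_\W\B$.

A map from $C'$ gives a map from $\tilde C$. The latter has degree zero on the bridges, so it descends to $C$. By Lemma \ref{closed} we obtain a proper morphism $\mathcal{Z}\to\M^+\times_{\W^+}\B$, and hence a proper morphism $\mathcal{Z}\to\M^+$. Pull (\ref{equiv}) back virtually to $\mathcal{Z}$ and push it forward. We find that $[\M^+]^{\vir}$ is the sum of the push-forwards of the classes $[\mathcal{Z}_k]^{\vir}/k!$, where $\mathcal{Z}_k=\mathcal{Z}\times_\B\mathfrak{P}_k$.

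{\it Step 3. The class of $\mathcal{Z}_k$.} Let $C^\circ$ be the universal curve over $\W^+_{g-k,n+k}$ with its own ghost tails contracted, pulled back to $\mathfrak{P}_k$. On $\mathfrak{P}_k$ we have $e_i=0$ for the $k$ chosen tails, and $u_i$ is a unit for the others. So $C'$ has $k$ distinguished cusps.

Let $\rho:C''\to C'$ be the normalisation at these cusps, and let $q_i$ be the sections lying over them. The curve $C''$ is $C^\circ$ with a rational component inserted at $x_{n+i}$ over the divisor $u_i=0$. The section $q_i$ is $v'=0$, and $x=u_iv'$. Hence the cotangent line $L_i$ at $q_i$ satisfies
\[
c_1(L_i)=\psi_{n+i}+\zeta_i ,
\]
where $\zeta_i$ is the class of $u_i=0$. This divisor is the zero section of $N_i$.

Maps from $C''$ of degree zero on the inserted components are the same as maps from $C^\circ$, and the obstruction theories agree. They form a $(\Pro^1)^k$-bundle over $\mathcal{N}_{g-k,n+k}\times(\Mbar_{1,1})^k$, whose virtual class is the flat pull-back. Differentiation at the $q_i$ gives an exact sequence
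\[
0\to\Os_{C'}\to\rho_*\Os_{C''}\to\bigoplus_iL_i\to0 .
\]
So $\mathcal{Z}_k$ is the zero locus, in this bundle, of the section $(df(q_i))_i$ of $\bigoplus_i\ev_{n+i}^*T_X\otimes L_i$. Tensoring the sequence with $f^*T_X$ and applying $R\pi_*$ gives the compatibility triangle of obstruction theories, just as for the gluing of a node in \cite{Be}. The push-forward of $[\mathcal{Z}_k]^{\vir}$ to the bundle is therefore its virtual class capped with
\[
\prod_{i=1}^kP_i(\psi_{n+i}+\zeta_i).
\]

Finally, push-forward along the $i$th factor $\Pro^1$ sends $1$ to $0$, and sends $\zeta_i^j$ to $c_1(N_i)^{j-1}$ for $j\geq1$. It sends $P_i(\psi_{n+i}+\zeta_i)$ to
\[
\frac{P_i(\psi_{n+i}+c_1(N_i))-P_i(\psi_{n+i})}{c_1(N_i)}=\gamma_i .
\]
The morphism $\mathcal{Z}_k\to\M^+$ is the projection followed by $\xi_k$, and the formula follows.
\end{proof}

\section{The Construction Finished}\label{finished}

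\subsection{Statement of theorems}
Recall that $X\subset\Pro^r$ is a projective scheme, that $\beta$ has degree $d>0$, and that $\T$ is the line bundle of Section \ref{lin}.

\begin{theorem}\label{general}
Let $\V$ be a compactification of type $(g,n,d)$, and assume {\rm(\ref{c})}.
\begin{enumerate}
\item[(i)] The stack $\M(\V)$ of $\V$-stable maps has a proper good moduli space $\mathbf{M}(\V)$.
\item[(ii)] If $\V$ is polarised by {\rm(\ref{taut})}, then $u\kappa+v\lambda+\sum_{i\leq n}w_i\psi_i+M\T$ is ample on $\mathbf{M}(\V)$ for all large $M$. With this linearisation every point of $J(\V)$ is semistable, and $\mathbf{M}(\V)=J(\V)/\!/SL(W)$.
\item[(iii)] If $\V$ is Deligne--Mumford, so is $\M(\V)$. If moreover $X$ is smooth, then $\M(\V)$ has a virtual class of the usual dimension.
\end{enumerate}
\end{theorem}

Now suppose that every curve in $X$ has degree at least three. Call a map \emph{$\alpha$-stable} if $\LL$ is ample, the domain has only the singularities permitted for $\alpha$ in Section \ref{curves}, and the map is not constant on any subcurve forbidden for $\alpha$. Write $\M(\alpha)$ for the stack of $\alpha$-stable maps of class $\beta$ from $n$-pointed curves of genus $g$.

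\begin{theorem}\label{HK}
Let $\alpha\in(2/3-\epsilon,1]$ be rational.
\begin{enumerate}
\item[(i)] $\M(\alpha)$ has a projective good moduli space $\mathbf{M}(\alpha)$. For large $M$, the class $(2-\alpha)\kappa+(12\alpha-11)\lambda+M\T$ is ample on it.
\item[(ii)] For $\alpha_c\in\{9/11,7/10,2/3\}$ there is a commutative diagram
\[
\begin{CD}
\M(\alpha_c+\epsilon) @>>> \M(\alpha_c) @<<< \M(\alpha_c-\epsilon)\\
@VVV @VVV @VVV\\
\mathbf{M}(\alpha_c+\epsilon) @>>> \mathbf{M}(\alpha_c) @<<< \mathbf{M}(\alpha_c-\epsilon)
\end{CD}
\]
whose upper arrows are open immersions and whose lower arrows are projective. It is a variation of GIT: the substack $\M(\alpha_c\pm\epsilon)$ is the locus which is $\pm\lambda$-semistable over $\mathbf{M}(\alpha_c)$.
\end{enumerate}
\end{theorem}

For smooth $X$, let $K^{\vir}$ be the virtual canonical class of $\M(\alpha)$. Let $\delta$ be the pull-back of the divisor of singular curves.

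\begin{corollary}\label{lc}
For large $M$, the class $K^{\vir}+\delta+M\T$ is ample on $\mathbf{M}(9/11)$ if $X\cong\Pro^2$, and on $\mathbf{M}(7/10)$ if $X\cong\Pro^3$.
\end{corollary}

An \emph{insertion} is a polynomial $t(z)\in H^*(X,\Q)[z]$. At the $i$th marking, the term $\gamma z^j$ stands for $\ev_i^*(\gamma)\psi_i^j$. We write $\langle\cdots\rangle_{g,\beta}$ and $\langle\cdots\rangle^{\ps}_{g,\beta}$ for the integrals of insertions over the virtual classes of stable and of pseudostable maps.

\begin{theorem}\label{GW}
Let $X$ be smooth of dimension $N$, and put $\mathbf{v}(z)=\sum_{j=0}^{N-2}c_{N-2-j}(X)z^j$. For every $g$, every $\beta\neq0$ and all insertions $t_1,\ldots,t_n$,
\[
\langle t_1,\ldots,t_n\rangle^{\ps}_{g,\beta}
=\sum_{k=0}^g\frac{1}{24^k\,k!}\,\langle t_1,\ldots,t_n,\underbrace{\mathbf{v},\ldots,\mathbf{v}}_{k}\rangle_{g-k,\beta}.
\]
\end{theorem}

\begin{corollary}\label{lowdim}
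The two theories agree if $X$ is a curve. Their primary invariants agree if $X$ is a surface. If $X$ is a Calabi--Yau threefold, then
\[
\sum_{g\geq0}\langle\ \rangle^{\ps}_{g,\beta}\,\hbar^{g-1}
=\sum_{g\geq0}\langle\ \rangle_{g,\beta}\Big(\frac{\hbar}{(1-\hbar/24)^2}\Big)^{g-1}.
\]
\end{corollary}

The last theorem does not involve $\V$ or condition (\ref{c}).

\begin{theorem}\label{nogo}
Let $g\geq24$, $d\geq g+1$ and $r\geq1$. There is a map of degree $d$ from a smooth curve of genus $g$ over $\C((t))$ to $\Pro^r$ which, after any extension of the base, has no limit that is a finite map from a reduced lci curve. Hence every compactification of the space of maps from smooth curves by maps from reduced lci curves contains maps with contracted components.
\end{theorem}

\subsection{The moduli spaces}
\begin{proof}[Proof of Theorem \ref{general}.]
(i) Consider a morphism to $\M(\V)$ from $\Theta_R\setminus0$ or $\overline{ST}_R\setminus0$. Its image is a finite set, so by Corollary \ref{independent} it factors through a chart. By Propositions \ref{gms} and \ref{affine}, the chart has a separated good moduli space. Theorem \ref{ahh}, applied to the chart, extends the morphism over $0$. The extension to $\M(\V)$ is unique, because the diagonal is affine and $0$ has codimension two in a regular stack. So $\M(\V)$ has a separated good moduli space, and Corollary \ref{existence} shows that it is proper.

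(ii) The last term of (\ref{taut}) is trivial on every chart, so Proposition \ref{ample} applies. By (\ref{J}), the morphism $J(\V)\to\mathbf{M}(\V)$ is a good quotient. Sections of powers of the ample bundle therefore pull back to invariant sections whose non-vanishing loci are affine and cover $J(\V)$.

(iii) The charts are representable over $[\V/S_d]$, and the stack $\Cur_{g,n}$ has pure dimension $3g-3+n$. Now apply Section \ref{virtual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HK} and Corollary \ref{lc}.]
Take $\V=\Mbar_{g,n+d}(\alpha)$, so that $b(\V)\leq2$. Let $h$ be transverse to $f$. Every component which is not contracted carries at least three points of $D_h$, and so lies in no forbidden subcurve of $(C,x,D_h)$. Contracted components carry no point of $D_h$. The forbidden subcurves of $(C,x,D_h)$ are thus the forbidden subcurves of $(C,x)$ on which $f$ is constant. Hence $\M(\alpha)=\M(\V)$, and (i) follows from Theorems \ref{afs} and \ref{general}.

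In (ii), the lower arrows exist by the universal property of good moduli spaces, and they are morphisms between projective schemes. The description of the semistable loci follows from Theorem \ref{afs}(ii) and Proposition \ref{vgit}.

For the corollary, let $X\cong\Pro^N$. We have
\[
K^{\vir}=13\lambda-2\delta+\psi-c_1(R\pi_*f^*T_X).
\]
By Grothendieck--Riemann--Roch, $c_1(R\pi_*f^*T_X)-N\lambda$ is a rational combination of $\langle A,A\rangle$ and $\langle A,\omega\rangle$. Both are trivial on every chart. So is
\[
\kappa-(12\lambda-\delta+\psi)=2\langle A,\LL\rangle-\langle A,A\rangle .
\]
On each chart, then, $K^{\vir}+\delta=\kappa-(N-1)\lambda$. The ample class of Theorem \ref{afs} is $\frac{13}{11}(\kappa-\lambda)$ at $\alpha=9/11$, and $\frac{13}{10}(\kappa-2\lambda)$ at $\alpha=7/10$. Apply Proposition \ref{ample}.
\end{proof}

\subsection{The invariants}
\begin{proof}[Proof of Theorem \ref{GW} and Corollary \ref{lowdim}.]
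The morphisms $\xi_k$ and $\mathcal{N}\to\M^-$ do not alter the curves near the markings. They therefore respect evaluation maps and $\psi$ classes. The coefficient of $\lambda_i$ in $\gamma_i$ is $-\mathbf{v}(\psi_{n+i})$, and $\int_{\Mbar_{1,1}}\lambda=1/24$. Proposition \ref{cycle} gives
\[
\langle t_1,\ldots,t_n\rangle_{g,\beta}
=\sum_{k}\frac{(-1)^k}{24^k\,k!}\,\langle t_1,\ldots,t_n,\mathbf{v},\ldots,\mathbf{v}\rangle^{\ps}_{g-k,\beta}.
\]
This holds for all $g$, $n$ and insertions. It says that the stable potential is the pseudostable potential translated by $-\hbar\mathbf{v}/24$, where $\hbar$ records the genus. Translating back proves the theorem.

For a curve $\mathbf{v}=0$. For a surface $\mathbf{v}=1$, and the string equation kills the terms with $k>0$ when the insertions are primary. For a Calabi--Yau threefold $\mathbf{v}=z$. The dilaton equation then gives
\[
\sum_k\frac{x^k}{k!}\langle \mathbf{v},\ldots,\mathbf{v}\rangle_{g,\beta}=(1-x)^{2-2g}\langle\ \rangle_{g,\beta},
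\]
and we put $x=\hbar/24$.
\end{proof}

{\it Remark.} In genus one the last formula reads $\langle\ \rangle^{\ps}_{1,\beta}=\langle\ \rangle_{1,\beta}-\frac1{12}\langle\ \rangle_{0,\beta}$. For the quintic this is the reduced invariant, as proved in \cite{BCM}.

\subsection{Contracted components persist}
We use the familiar fact that the stable limits of the smoothings of an lci curve form a rationally chain connected set (cf.\ \cite{FS}).

\begin{proof}[Proof of Theorem \ref{nogo}.]
The coarse space $\overline{M}_g$ is of general type \cite{HM,EH}. Choose a smooth curve $C$ without automorphisms such that no rational curve in $\overline{M}_g$ passes through $[C]$. Let $q\in C$ be a general point, and let $u$ be a function whose only pole is at $q$ and has order $d$. Our map is $tu:C\to\Pro^1\subset\Pro^r$.

Suppose that it extends to $\mathcal{C}\to\Pro^1_R$, where the special fibre $C_0$ is reduced, lci and finite over $\Pro^1$. Extending the ground field if necessary, we may assume that it is the residue field of $R$. On each component of $C_0$ the function $tu$ is a unit at the generic point, so $u$ has a pole. The corresponding valuation of $C\times\Spec R$ is therefore centred at the closed point $q$ of the special fibre. It follows that every component of $C_0$ is rational.

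Let $\mathcal{C}_S\to(S,0)$ be an algebraic versal deformation of $C_0$. Since $C_0$ is reduced and lci, both $S$ and $\mathcal{C}_S$ are smooth. Resolve the rational map $S\dashrightarrow\overline{M}_g$ by blow-ups with smooth centres. The fibre over $0$ of such a sequence of blow-ups is rationally chain connected. Its image contains $[C]$, so by the choice of $C$ the image is that point. Hence the rational map is regular at $0$.

After shrinking $S$, it defines a family $\mathcal{C}'\to S$ of smooth curves, birational to $\mathcal{C}_S$, with fibre $C$ over $0$. The rational map $\mathcal{C}_S\dashrightarrow\mathcal{C}'$ has smooth source, and the fibres of $\mathcal{C}'\to S$ contain no rational curves. So it is a morphism. It is proper and dominant, and hence $C_0$ surjects onto $C$. This is impossible, as the components of $C_0$ are rational.
\end{proof}

\end{document}
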